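\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ret}{\mathsf{N}}
\newcommand{\reff}{\mathsf{R}_{\mathrm{eff}}}

\title{Optimal exponents for random walk on planar graphs\\ of uniform polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a planar graph with uniform polynomial growth of degree $d>2$. Ebrahimnejad and Lee showed that $G$ can be transient. We determine how transient it can be. The expected number of returns after time $t$ can decay like $t^{-a}$ for every $a<\min\{(d-2)/2,\,2/(d+1)\}$, and never for $a$ equal to this value. We also locate the threshold for transience: there are transient triangulations of the plane with uniform growth $r^2\log^a r$ exactly when $a>1$.

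We further prove that the walk on $G$ is always subdiffusive, confirming a conjecture of Benjamini and Papasoglu (2011). The supremum of the possible speed exponents is $\min\{1/2,\,2/(d+1)\}$, and it is not attained. For unimodular random graphs, the speed exponent is strictly below $1/\max\{2,d-1\}$. Thus the loss of $\e$ in the examples of Ebrahimnejad and Lee cannot be avoided.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An infinite graph has \emph{uniform volume growth of rate $\Phi$} if, for some $K\geq 1$,
\begin{equation}\label{eq:growth}
K^{-1}\Phi(r)\leq |B(x,r)|\leq K\,\Phi(r)\qquad\text{for all vertices $x$ and all $r\geq 1$}.
\end{equation}
When $\Phi(r)=r^d$, one speaks of \emph{uniform polynomial growth of degree $d$}. We write $\cP(d,K)$ for the class of planar graphs satisfying \eqref{eq:growth} with $\Phi(r)=r^d$.

Planar graphs with $d>2$ serve as deterministic models for random surfaces such as the uniform infinite planar triangulation, whose balls have volume $r^{4+o(1)}$ \cite{Ang03}. Benjamini and Schramm \cite{BS01} gave tree-like examples of large degree. Benjamini and Papasoglu \cite{BP11} proved that in any such graph, a ball of radius $r$ is cut off from infinity by $O(r)$ vertices. These bottlenecks suggest that simple random walk $\{X_t\}$ is both recurrent and subdiffusive, and both statements appear as conjectures in \cite[\S 3]{BP11}.

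Ebrahimnejad and Lee \cite[Thm.~1.1]{EL21} disproved the first conjecture. They constructed a transient planar graph with uniform polynomial growth of each rational degree $d>2$, and sketched an extension to real $d$. We find the optimal quantitative form of their theorem. A natural measure of transience is the expected number of returns after time $t$,
\[
\ret_t(x):=\sum_{n\geq t}\Pr_x[X_n=x].
\]
In a transient graph, $\ret_t(x)/\ret_0(x)$ is the probability of visiting $x$ at some time $n\geq t$. For $d>2$, set
\[
\zeta:=\min\{d-2,1\},\qquad
\beta:=\min\Big\{\frac12,\frac{2}{d+1}\Big\},\qquad
\theta:=\zeta\beta=\min\Big\{\frac{d-2}{2},\frac{2}{d+1}\Big\}.
\]

\begin{theorem}\label{thm:rate}
Let $d>2$ be real.
\begin{enumerate}
\item[(a)] For every $K$ there are $\e,c>0$ such that $\ret_t(x)\geq c\,t^{-\theta+\e}$ for all $G\in\cP(d,K)$, $x\in V(G)$ and $t\geq 1$.
\item[(b)] For every $\e>0$ there are a planar graph with uniform polynomial growth of degree $d$, a vertex $o$ and a constant $C$ such that $\ret_t(o)\leq C\,t^{-\theta+\e}$ for all $t\geq1$.
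\end{enumerate}
\end{theorem}

The exponent $\theta$ is largest at $d=3$, where it equals the exponent $1/2$ of $\mathbb Z^3$, and it tends to $0$ as $d\to\infty$. In particular, the spectral dimension of a planar graph with uniform polynomial growth, when it exists, is less than $3$. On the other hand, even return probabilities are nonincreasing, so the graphs in (b) satisfy $\Pr_o[X_{2t}=o]=O(t^{-1-\theta+\e})$.

One may also ask how little growth suffices for transience. Here planarity and uniformity turn out to impose nothing beyond the classical volume test.

\begin{theorem}\label{thm:threshold}
Let $\Phi:[1,\infty)\to(0,\infty)$ be such that $\Phi(r)/r^2$ is nondecreasing. There is a transient planar graph with uniform volume growth of some rate $\tilde\Phi\leq\Phi$ if and only if
\begin{equation}\label{eq:test}
\int_1^\infty\frac{r\,dr}{\Phi(r)}<\infty .
\end{equation}
In that case the graph can be taken to be a triangulation of the plane. If moreover
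$\sum_{n\geq 0}\big(\frac{\Phi(4^{n+1})}{16\,\Phi(4^n)}-1\big)^2<\infty$,
then one can take $\tilde\Phi=\Phi$.
\end{theorem}

For instance, the rate $r^2\log^a(2r)$ admits a transient planar graph precisely when $a>1$.

The second conjecture of \cite{BP11} asserts that $\E\,d_G(X_0,X_t)=O(t^{\alpha})$ for some $\alpha<1/2$. Earlier work on it concerns unimodular random graphs. Lee \cite{Lee17} proved a bound with exponent $1/\max\{2,d-1\}$ in that setting (see \cite[Thm.~1.2]{EL21}), which gives subdiffusivity for $d>3$. Ebrahimnejad and Lee \cite[Thm.~1.3]{EL21} gave unimodular examples with exponent at least $1/(\max\{2,d-1\}+\e)$, for each rational $d\geq 2$ and each $\e>0$. As far as we know, the conjecture was open for $2<d\leq3$ even under unimodularity, and open for every $d>2$ in general. We prove it in full, with the optimal exponent.

\begin{theorem}\label{thm:speed}
Let $d>2$ be real.
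\begin{enumerate}
\item[(a)] For every $K$ there are $\e,C>0$ such that for all $G\in\cP(d,K)$, $x\in V(G)$ and $t\geq1$,
\[
\E_x\Big[\max_{n\leq t}d_G(x,X_n)\Big]\leq C\,t^{\beta-\e}.
\]
\item[(b)] For every $\e>0$ there are a planar graph $G$ with uniform polynomial growth of degree $d$, a vertex $o$ and a constant $c>0$ such that $\E_o\,d_G(o,X_t)\geq c\,t^{\beta-\e}$ for all $t\geq1$.
\end{enumerate}
\end{theorem}

For $2<d\leq 3$, the new content is part (a), since the examples of \cite{EL21} are already nearly diffusive. For $d>3$, we have $2/(d+1)>1/(d-1)$, so (b) shows that Lee's bound fails without unimodularity. With unimodularity, it can always be improved by a power.

\begin{theorem}\label{thm:unimodular}
For every $d>2$ and $K$ there are $\e,C>0$ such that the following holds. If $(G,\rho)$ is a unimodular random graph with $G\in\cP(d,K)$ almost surely, and $X_0=\rho$, then for all $t\geq 1$,
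\[
\E\Big[\max_{n\leq t}d_G(\rho,X_n)\Big]\leq C\,t^{1/(\max\{2,d-1\}+\e)}.
\]
\end{theorem}

\medskip\noindent{\bf Annular resistances.}
The volume bound and the separators of \cite{BP11} show that an annulus at scale $R$ has resistance at least of order $R^{2-d}$ and $R^{-1}$, respectively. The examples of \cite[Thm.~1.5]{EL21} come within a factor $R^{\e}$ of the latter bound when $d\geq3$. The strict inequalities above all stem from the fact that neither bound is ever attained.

\begin{theorem}\label{thm:resist}
For every $d>2$ and $K$ there are $\e,c>0$ such that for all $G\in\cP(d,K)$, $x\in V(G)$ and integers $R\geq1$,
\[
\reff\big(B(x,R)\leftrightarrow V(G)\setminus B(x,2R)\big)\geq c\,R^{-\zeta+\e}.
\]
\end{theorem}

Theorem~\ref{thm:examples} shows that $\zeta$ is optimal for every $d>2$.

To prove Theorem~\ref{thm:resist}, we place separators at many different scales and average the weights they carry. These weights are nearly orthogonal, so the average gains an arbitrarily large constant factor, and iterating turns this into a power. The use of separators to build weights that slow down the walk is due to Lee \cite{Lee17}. The iteration is modeled on the submultiplicativity of combinatorial modulus in the theory of conformal dimension \cite{KL04,BK13}. An almost sure version of Theorem~\ref{thm:unimodular} could also be deduced from Theorem~\ref{thm:resist} and Lee's inequalities between scaling exponents \cite{Lee20}; we give a short direct proof.

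Without unimodularity there is no stationarity, and the walk might favor the places where the weights are large. As a substitute, we use the fact that a ball of radius $s$ has relaxation time $O(s^{d+1})$. This is the source of the denominator $d+1$. For $d>3$, the extremal examples consist of a graph of cubic growth with trees attached, and the trees relax exactly this slowly.

We leave three finer questions open: the best dependence of $\e$ on $K$; the irregular rates $\Phi$ for which one can take $\tilde\Phi=\Phi$; and, for $d>3$, the best lower bound on $\Pr_x[X_{2t}=x]$ that holds at every individual time $t$.

\subsection{Preliminaries}

All graphs are simple, connected and locally finite. For $G=(V,E)$, let $d_G$ be the path metric. We write $B(x,r)$ for the closed ball, $\Sigma(x,r)$ for the sphere, and $B(A,r)$ for the closed $r$-neighborhood of a set $A$. The notation $a\lesssim a'$ means $a\leq Ca'$, where the dependence of $C$ is specified in each section, and $a\asymp a'$ means $a\lesssim a'\lesssim a$.

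A set is \emph{$s$-separated} if its points are at mutual distance at least $s$. An \emph{$s$-net} of $A$ is a maximal $s$-separated subset of $A$; every point of $A$ is at distance less than $s$ from it. If $G\in\cP(d,K)$, then degrees are at most $K$. Comparing volumes of disjoint balls also shows that every $s$-separated set $Z$ satisfies
\begin{equation}\label{eq:net}
|Z\cap B(x,r)|\leq C(d,K)\,(r/s)^d,\qquad 1\leq s\leq r.
\end{equation}
In particular, $B(x,r)$ is covered by that many balls of radius $s$.

\subsubsection{Dirichlet forms}

Let $P$ be the transition operator of the walk. It is a self-adjoint contraction for the inner product $\langle f,h\rangle:=\sum_v\deg(v)f(v)h(v)$, whose norm we denote by $\|\cdot\|$. Define
\[
\cE(f,h):=\sum_{uv\in E}(f(u)-f(v))(h(u)-h(v)),\qquad \cE(f):=\cE(f,f).
\]
Then $\cE(f,h)=\langle(I-P)f,h\rangle$ whenever $h$ has finite support or $f,h\in\ell^2$. Expanding edge by edge gives
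\begin{equation}\label{eq:identity}
\cE(f,\phi^2f)=\cE(\phi f)-\sum_{uv\in E}f(u)f(v)\big(\phi(u)-\phi(v)\big)^2,
\end{equation}
which we use when $\phi$ has finite support, or when $\phi$ is bounded and $f\in\ell^2$. With $\delta_x:=\1_{\{x\}}/\deg(x)$, we have $\langle\delta_x,h\rangle=h(x)$ and $P^n\delta_x(v)=\Pr_x[X_n=v]/\deg(v)$.

For effective resistance, the Dirichlet and Thomson principles, and the Nash-Williams criterion, we refer to \cite[Ch.~2]{LP16}. A random rooted graph $(G,\rho)$ is \emph{unimodular} \cite{AL07} if $\E\sum_yF(G,\rho,y)=\E\sum_yF(G,y,\rho)$ for every nonnegative, measurable, isomorphism-invariant function $F$.

\section{Transient planar graphs of prescribed growth}\label{sec:examples}

In this section we prove Theorem~\ref{thm:threshold} and the following statement, which contains Theorem~\ref{thm:rate}(b). Implicit constants may depend on the parameters of the graph being constructed.

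\begin{theorem}\label{thm:examples}
For every $d>2$ and $0<\eta<\zeta/2$, there are a planar graph $G$ with uniform polynomial growth of degree $d$ and a vertex $o$ such that for all integers $R,t\geq1$,
\[
\reff\big(B(o,R)\leftrightarrow V(G)\setminus B(o,2R)\big)\lesssim R^{-\zeta+\eta}
\qquad\text{and}\qquad
\ret_t(o)\lesssim t^{-\beta(\zeta-2\eta)}.
\]
\end{theorem}

\subsection{Circular tilings and dual graphs}

We start from a variant of the column tilings of \cite{EL21}. The columns are closed into circles, and their sizes are rounded to powers of two. This allows real parameters that vary with the scale, and makes the Green function explicit.

Fix an integer $b\geq4$ and a bounded sequence of real numbers $a_0,a_1,\ldots\geq1$. For an integer $j\geq0$, let $w(j)$ be the product of the $a_n$ over those $n$ for which the digit of $b^n$ in the base-$b$ expansion of $j$ is neither $0$ nor $b-1$. Define
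\begin{align}
g_n&:=b^{-n}\sum_{0\leq j<b^n}w(j)=\prod_{l<n}\Big(\frac2b+\frac{b-2}{b}\,a_l\Big),\label{eq:g}\\
\varrho_n&:=b^{-n}\sum_{0\leq j<b^n}\frac1{w(j)}=\prod_{l<n}\Big(\frac2b+\frac{b-2}{b}\cdot\frac1{a_l}\Big).\label{eq:rho}
\end{align}

\begin{observation}\label{obs:digits}
For $i,n\geq0$ and $0\leq j<b^n$, we have $w(ib^n+j)=w(ib^n)\,w(j)$ and $w((i+1)b^n)\asymp w(ib^n)$. Indeed, adding one to $i$ turns a run of digits $b-1$ into zeros, which does not affect $w$, and alters one further digit.
\end{observation}

\begin{definition}
Let $m_0:=1$. For $j\geq1$, let $m_j$ be the least power of two that is at least $4jw(j)$. The graph $H$ has \emph{levels} $j=0,1,2,\ldots$, and its vertices at level $j$ are the $m_j$ closed dyadic arcs of length $1/m_j$ in $\R/\mathbb Z$. Two vertices are adjacent if they are consecutive arcs on one level, or nested arcs on consecutive levels. The vertex at level $0$ is called $o$.
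\end{definition}

The graph $H$ is dual to a tiling of the plane by a disk and annular sectors. It is therefore planar, and its faces are triangles and quadrilaterals. Since $m_{j+1}\asymp m_j$, its degrees are bounded. The level of a vertex $v$ equals $|v|:=d_H(o,v)$.

\subsection{Volume growth}

\begin{lemma}\label{lem:volume}
For all $v\in V(H)$ and $b^n\leq r<b^{n+1}$, it holds that $|B(v,r)|\asymp r^2g_n$.
\end{lemma}

\begin{proof}
As $g_{n+1}\asymp g_n$, it is enough to prove $|B(v,b^n)|\lesssim b^{2n}g_n\lesssim|B(v,3b^n)|$. Let $J_i:=\{ib^n,\ldots,(i+1)b^n-1\}$ and $m^*_i:=m_{ib^n}$. For $i\geq1$, Observation~\ref{obs:digits} gives
\begin{equation}\label{eq:blocks}
m^*_{i+1}\asymp m^*_i\asymp\min_{j\in J_i}m_j,\qquad \sum_{j\in J_i}m_j\asymp m^*_i\,b^ng_n .
\end{equation}
Let $i$ be such that $|v|\in J_i$.

If $i\leq1$, then $B(v,b^n)$ lies in the levels below $3b^n$. These contain $\lesssim b^n\sum_{j<3b^n}w(j)\lesssim b^{2n}g_n$ vertices. If $i\geq2$, the ball lies in the levels $J_{i-1}\cup J_i\cup J_{i+1}$, where every arc has length $\lesssim1/m_i^*$. Adjacent vertices are intersecting arcs, so the arcs of the ball cover a set of measure $\lesssim b^n/m_i^*$. Thus the ball has $\lesssim m_jb^n/m_i^*$ vertices at level $j$. Summing with \eqref{eq:blocks} gives the upper bound.

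For the lower bound, move from $v$ out to level $(i+1)b^n$ and then along that level, which has $m^*_{i+1}\geq b^n$ vertices. Within $2b^n$ steps one reaches each of $b^n$ consecutive arcs. Their union $I$ has length $b^n/m^*_{i+1}$. An arc at a level $j\in J_{i+1}$ that overlaps $I$ in positive length is reached in at most $b^n$ further steps: follow the arcs containing a fixed non-dyadic point of the overlap. There are at least $m_jb^n/m^*_{i+1}$ such arcs at level $j$, and \eqref{eq:blocks} completes the proof.
\end{proof}

\subsection{Effective resistances}

There are $c_j:=\max\{m_j,m_{j+1}\}$ edges between levels $j$ and $j+1$, and they are evenly distributed over the vertices of each of the two levels. Put $\Gamma_j:=\sum_{i\geq j}1/c_i$. By \eqref{eq:rho},
\begin{equation}\label{eq:dyadic}
\sum_{b^n\leq j<b^{n+1}}\frac1{c_j}\leq b^{-n}\sum_{j<b^{n+1}}\frac{1}{w(j)}= b\varrho_{n+1}\leq b\varrho_n .
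\end{equation}
Suppose that $\sum_n\varrho_n<\infty$, and define $\Gamma(v):=\Gamma_{|v|}$. The gradient of $\Gamma$ sends $1/c_j$ along each edge from level $j$ to level $j+1$. By the even distribution of the edges, this is a unit flow from $o$ to infinity. Hence
\begin{equation}\label{eq:green}
(I-P)\Gamma=\delta_o,\qquad \cE\big(\min\{\Gamma,\Gamma_j\}\big)=\Gamma_j\quad(j\geq0).
\end{equation}
The flow has finite energy $\Gamma_0$, so $H$ is transient.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
The sequence $\kappa_n:=\Phi(4^n)/16^n$ is nondecreasing, and \eqref{eq:test} is equivalent to $\sum_n1/\kappa_n<\infty$.

Necessity is classical. A graph with uniform growth of rate at most $\Phi$ has bounded degrees. Let $\Pi_j$ be the set of edges between $\Sigma(x,j)$ and $\Sigma(x,j+1)$. By Cauchy--Schwarz, $\sum_{4^{n-1}\leq j<4^n}|\Pi_j|^{-1}\gtrsim1/\kappa_n$. So if \eqref{eq:test} fails, the Nash-Williams criterion gives recurrence.

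Now assume \eqref{eq:test}. We claim that there is a positive nondecreasing sequence $\tilde\kappa_n\leq\kappa_n$ such that
\[
\sum_n\frac1{\tilde\kappa_n}<\infty\qquad\text{and}\qquad\sum_n\alpha_n^2<\infty,\quad\text{where }\alpha_n:=\frac{\tilde\kappa_{n+1}}{\tilde\kappa_n}-1 .
\]
Under the last hypothesis of the theorem, take $\tilde\kappa_n=\kappa_n$. In general, take $\tilde\kappa_n:=\min_{l\leq n}\kappa_l\big(\frac{n+1}{l+1}\big)^2$. Then $\tilde\kappa_{n+1}=\min\{\kappa_{n+1},\tilde\kappa_n(\frac{n+2}{n+1})^2\}$, so $0\leq\alpha_n\leq3/(n+1)$. Monotonicity gives $(l+1)^2/\kappa_l\leq2\sum_{i\leq l}(i+1)/\kappa_i$, and therefore
\[
\sum_n\frac1{\tilde\kappa_n}\leq\sum_n\frac{2}{(n+1)^2}\sum_{i\leq n}\frac{i+1}{\kappa_i}\leq4\sum_i\frac1{\kappa_i}<\infty .
\]

Construct $H$ with $b=4$ and $a_n=1+2\alpha_n$. By \eqref{eq:g} and \eqref{eq:rho},
\[
g_n=\frac{\tilde\kappa_n}{\tilde\kappa_0},\qquad g_n\varrho_n=\prod_{l<n}\frac{(1+\alpha_l)^2}{1+2\alpha_l}\leq\prod_{l<n}(1+\alpha_l^2)\lesssim1 .
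\]
Thus $\sum_n\varrho_n<\infty$ and $H$ is transient. By Lemma~\ref{lem:volume}, it has uniform growth of rate $\tilde\Phi$, where $\tilde\Phi(r):=r^2\tilde\kappa_n\leq\Phi(r)$ for $4^n\leq r<4^{n+1}$. If $\tilde\kappa_n=\kappa_n$ for all $n$, then $\tilde\Phi\asymp\Phi$.

Finally, add a diagonal to each quadrilateral face. This gives a triangulation of the plane, preserves transience, and changes distances by a factor of at most two.
\end{proof}

\subsection{Returns to the origin}

The next lemma holds in any graph. It bounds late returns by splitting the Green function into a part of small norm and a part of small energy.

\begin{lemma}\label{lem:split}
Suppose that $(I-P)\Gamma=\delta_o$ and $\cE(\Gamma)<\infty$. For every finitely supported $f$ and every integer $t\geq1$,
\[
\ret_{2t}(o)\leq\deg(o)\Big(\frac{\|f\|^2}{t}+2\,\cE(\Gamma-f)\Big).
\]
\end{lemma}

\begin{proof}
Let $Q:=P^{t-1}(I+P)/2$. For $|\lambda|\leq1$, we have
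\[
\tfrac14(1-\lambda)(1+\lambda)^2\lambda^{2t-2}\leq\tfrac12(1-\lambda^2)\lambda^{2t-2}\leq\tfrac1{2t}.
\]
So the spectral theorem gives $\cE(Qf)\leq\|f\|^2/(2t)$. It also gives $\cE(Qh)\leq\cE(h)$ for $h\in\ell^2$.

Fix $q\in(0,1)$, and put $h:=(I-qP)^{-1}Q\delta_o$ and
\[
Y_q:=\langle Q\delta_o,h\rangle=\langle(I-qP)h,h\rangle\geq q\,\cE(h).
\]
The identity $h'(o)=\cE(\Gamma,h')$ holds for finitely supported $h'$, and hence for all $h'\in\ell^2$ by continuity. Taking $h'=Qh$ yields
\[
Y_q=\cE(Qf,h)+\cE(\Gamma-f,Qh)\leq\Big(\cE(Qf)^{1/2}+\cE(\Gamma-f)^{1/2}\Big)(Y_q/q)^{1/2}.
\]
Thus $qY_q\leq\|f\|^2/t+2\cE(\Gamma-f)$. Expand $(I-qP)^{-1}$ as a power series. As $q\uparrow1$,
\[
Y_q\ \uparrow\ \frac{\ret_{2t-2}(o)+2\ret_{2t-1}(o)+\ret_{2t}(o)}{4\deg(o)}\geq\frac{\ret_{2t}(o)}{\deg(o)} .\qedhere
\]
\end{proof}

For the rest of the section, fix $d$ and $\eta$ as in Theorem~\ref{thm:examples}. As in \cite{EL21}, we take $b$ large: choose $b\geq4$ with $b^\eta\geq3$. Let every $a_n$ equal the solution $a$ of $\frac2b+\frac{b-2}ba=b^\zeta$. By Lemma~\ref{lem:volume}, $H$ has uniform polynomial growth of degree $2+\zeta=\min\{d,3\}$. Since $a\geq b^\zeta$ and $\zeta\leq1$, we have $\varrho_n\leq(3b^{-\zeta})^n\leq b^{-n(\zeta-\eta)}$. Then \eqref{eq:dyadic} gives
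\begin{equation}\label{eq:decay}
\Gamma_j\lesssim(j+1)^{-\zeta+\eta}.
\end{equation}
Restricting the gradient flow to the levels from $R$ to $2R+1$ shows that
\begin{equation}\label{eq:annulus}
\reff\big(B(o,R)\leftrightarrow V(H)\setminus B(o,2R)\big)\leq\Gamma_R\lesssim R^{-\zeta+\eta}.
\end{equation}

Define $F_R:=\max\{\Gamma-\Gamma_R,0\}$, which is supported on the levels below $R$. Suppose $Z\subseteq V(H)$ is $2^l$-separated and $|z|+1\geq2^l$ for all $z\in Z$. Grouping the points according to $2^i\leq|z|+1<2^{i+1}$ and using \eqref{eq:net} and \eqref{eq:decay}, we get
\begin{equation}\label{eq:sum}
\sum_{z\in Z}F_R(z)^2\lesssim\sum_{i:\,2^l\leq2^i\leq R}2^{(i-l)(2+\zeta)}\,2^{-2i(\zeta-\eta)}\lesssim2^{-l(2+\zeta)}R^{2-\zeta+2\eta}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:examples} for $d\leq3$]
Take $G=H$, and apply Lemma~\ref{lem:split} with $f=F_R$ and $t=R^2$. By \eqref{eq:green}, \eqref{eq:decay}, and \eqref{eq:sum} with $l=0$, we obtain $\ret_{2R^2}(o)\lesssim R^{-\zeta+2\eta}$. Since $\beta=1/2$ and $\ret_t(o)$ is finite and nonincreasing in $t$, the bound for all $t$ follows. The resistance bound is \eqref{eq:annulus}.
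\end{proof}

\subsection{Degrees of growth above three}

Now let $d>3$, so that $\zeta=1$ and $H$ has cubic growth. We supply the missing volume by attaching trees, built in the manner of \cite[\S3.3]{BS01}.

Let $k_n$ be the least integer with $k_0k_1\cdots k_n\geq2^{(n+1)d}$. By induction, $2^{nd}\leq k_0\cdots k_{n-1}<2^{nd+1}$ and $2\leq k_n\leq2^d+1$. Each tree $T_n$ has two distinguished leaves, called \emph{terminals}. The tree $T_0$ is a single edge. To form $T_{n+1}$, take $k_n$ copies of $T_n$, identify one terminal from each into a single vertex, and keep two of the remaining terminals. We root $T_n$ at one of its terminals.

\begin{lemma}\label{lem:trees}
The trees $T_n$ have uniformly bounded degrees, and $T_n$ has diameter $2^n$ and $\asymp2^{nd}$ vertices. For $l\geq n$:
\begin{enumerate}
\item[(a)] Every ball of radius $2^n$ in $T_l$ has $\asymp2^{nd}$ vertices.
\item[(b)] There is a function $\chi:V(T_l)\to[0,1]$ that equals $1$ at the root, has $\cE(\chi)=2^{-n}$, and is supported on $\lesssim2^{nd}$ vertices.
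\end{enumerate}
\end{lemma}

\begin{proof}
The first sentence follows by induction, as does the fact that the terminals of $T_n$ are at distance $2^n$. The tree $T_l$ is a union of copies of $T_n$ that meet only at terminals. A ball of radius $2^n$ contains a copy through its center, and is covered by that copy and the boundedly many copies touching it. This proves (a).

For (b), the root is a leaf, so the copy of $T_n$ containing it is attached to the rest of $T_l$ only at its other terminal. Let $\chi$ decrease linearly from $1$ to $0$ along the path between these two terminals, and be constant on every branch hanging off the path.
\end{proof}

Let $Z_0:=V(H)$. For $l\geq1$, let $Z_l$ be a $2^l$-net of $Z_{l-1}\setminus B_H(o,2^l)$. The \emph{rank} of $z\in V(H)$ is the largest $l$ with $z\in Z_l$; it is finite. We claim that
\begin{equation}\label{eq:dense}
d_H(v,Z_n)\leq6\cdot2^n\qquad\text{for all } v\in V(H),\ n\geq0 .
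\end{equation}
Suppose first that $|v|\geq2^{n+2}$. Then $d_H(v,Z_l)<2^{l+1}$ for all $l\leq n$, by induction on $l$: the point of $Z_{l-1}$ nearest to $v$ lies outside $B_H(o,2^l)$, so it is within $2^l$ of $Z_l$. Any other vertex is within $2^{n+2}$ of such a $v$, and \eqref{eq:dense} follows.

Form $G$ by identifying each $z\in V(H)$ with the root of a new copy of $T_l$, where $l$ is the rank of $z$. Then $G$ is planar with bounded degrees. Distances within $H$ and within each tree are unchanged.

\begin{lemma}
The graph $G$ has uniform polynomial growth of degree $d$.
\end{lemma}

\begin{proof}
Let $v$ lie in the tree rooted at $z$, and fix $n\geq 0$. If $z$ has rank at least $n$, then $|B_G(v,2^n)|\gtrsim2^{nd}$ by Lemma~\ref{lem:trees}(a). Otherwise $d_G(v,z)\leq2^n$, and by \eqref{eq:dense} the ball $B_G(v,8\cdot2^n)$ contains the ball of radius $2^n$ about the root of a tree of rank at least $n$. This proves the lower bound.

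The ball $B_G(v,2^n)$ meets only trees rooted in $B_H(z,2^n)$. By \eqref{eq:net}, only $O(1)$ of these have rank at least $n$, and each contributes $\lesssim2^{nd}$ vertices by Lemma~\ref{lem:trees}(a). For $l<n$, there are $\lesssim2^{3(n-l)}$ trees of rank $l$. As $d>3$, together they contribute $\lesssim\sum_{l<n}2^{3(n-l)}2^{ld}\lesssim2^{nd}$ vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples} for $d>3$]
Extend $\Gamma$ to $G$ by making it constant on each tree. Then \eqref{eq:green} and \eqref{eq:annulus} remain true in $G$.

Let $s:=2^n$ and $R:=s^2$. On the tree rooted at $z$, define $f:=F_R(z)$ if $z$ has rank less than $n$. Otherwise define $f:=F_R(z)\chi$, with $\chi$ from Lemma~\ref{lem:trees}(b). Estimate \eqref{eq:sum} applies to each $Z_l$, and gives
\begin{align*}
\|f\|^2&\lesssim\sum_{l\leq n}2^{ld}\sum_{z\in Z_l}F_R(z)^2\lesssim s^{d-3}R^{1+2\eta},\\
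\cE(\Gamma-f)&=\Gamma_R+\frac1s\sum_{z\in Z_n}F_R(z)^2\lesssim R^{-1+\eta}+s^{-4}R^{1+2\eta}.
\end{align*}
With $t:=\lceil s^{d+1}\rceil$, Lemma~\ref{lem:split} now yields $\ret_{2t}(o)\lesssim R^{-1+2\eta}\asymp t^{-\beta(1-2\eta)}$. Monotonicity extends the bound to all $t$.
\end{proof}

\section{Bounds for all planar graphs of uniform polynomial growth}

Throughout this section, $d>2$ and $G=(V,E)\in\cP(d,K)$, and implicit constants depend only on $d$ and $K$. The \emph{span} of a simple path is the distance in $G$ between its endpoints.

\begin{definition}
Let $s\geq1$ be an integer. A weight $\omega:V\to[0,\infty)$ is \emph{$s$-admissible} if $\omega(\gamma):=\sum_{v\in\gamma}\omega(v)\geq1$ for every simple path $\gamma$ of span at least $s$. Its \emph{cost at scale $s$} is $\sup_x\sum_{v\in B(x,s)}\omega(v)^2$.
\end{definition}

All of our bounds rest on the next theorem, which is proved in Sections~\ref{sec:separators} and~\ref{sec:weights}.

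\begin{theorem}\label{thm:weights}
There is a number $\e_0=\e_0(d,K)\in(0,\zeta)$ such that for every integer $s\geq1$, some $s$-admissible weight has cost $\lesssim s^{\zeta-\e_0}$ at scale $s$.
\end{theorem}

\begin{observation}\label{obs:subpaths}
A simple path $\gamma$ of span $D\geq s$ has at least $D/(3s)$ vertex-disjoint subpaths of span at least $s$. Indeed, for each integer $i\geq0$ with $(2i+1)s\leq D$, some subpath crosses the annulus with radii $2is$ and $(2i+1)s$ about the first vertex of $\gamma$ without leaving it. In particular, $\omega(\gamma)\geq D/(3s)$ whenever $\omega$ is $s$-admissible.
\end{observation}

\subsection{Annular separators}\label{sec:separators}

The next lemma is a version of the theorem of Benjamini and Papasoglu \cite{BP11}, and the use of winding numbers to shorten a curve is theirs. We include a proof because we need the separator to consist of boundedly many paths, and to block all routes across the annulus, including those that do not lead to infinity.

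\begin{lemma}\label{lem:separator}
For every $x\in V$ and integer $r\geq1$, there is a set $S(x,r)\subseteq B(x,3r)\setminus B(x,r)$ that meets every path from $B(x,r)$ to $V\setminus B(x,4r)$, and that is the union of $O(1)$ paths with fewer than $r$ edges each.
\end{lemma}

\begin{proof}
Draw the finite connected graph $G':=G[B(x,5r)]$ on the sphere $\mathbb S^2$. Let $Z$ and $Y$ be $r$-nets of $\Sigma(x,2r)$ and $\Sigma(x,4r)$. Both have size $O(1)$ by \eqref{eq:net}. For each $u\in\Sigma(x,2r)$, fix a geodesic $\pi_u$ of length less than $r$ from $u$ to a point $z(u)\in Z$. Its vertices are at distance strictly between $r$ and $3r$ from $x$.

Fix $y\in Y$, and let $W$ be the vertex set of the component of $G'\setminus B(x,2r-1)$ containing $y$. Both $W$ and its complement induce connected subgraphs of $G'$. So the edges between them form a minimal cut, which corresponds to a cycle in the dual graph. This cycle is a Jordan curve that separates $x$ from $y$ and meets the drawing only by crossing each cut edge once.

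Slide each crossing point along its edge to the endpoint in $W$. We obtain a closed curve with winding number $\pm1$ in the annulus $\mathbb S^2\setminus\{x,y\}$. It meets the drawing only at vertices $u_1,\ldots,u_m\in\Sigma(x,2r)$, visited in this cyclic order, possibly with repetitions.

Define the $i$th \emph{link} to be the curve that runs from $z(u_i)$ to $u_i$ along $\pi_{u_i}$, follows the closed curve to $u_{i+1}$, and continues to $z(u_{i+1})$ along $\pi_{u_{i+1}}$. The concatenation of all $m$ links has winding number $\pm1$. Among closed concatenations of links with nonzero winding number, choose one with the fewest links. No two of its links start at the same point of $Z$. Otherwise it would split into two shorter closed concatenations, one of them with nonzero winding number. Hence it has at most $|Z|$ links, and its intersection with the drawing lies in at most $2|Z|$ of the geodesics $\pi_u$. Let $S_y$ be the vertex set of these geodesics. A closed curve with nonzero winding number meets every arc from $x$ to $y$, so $S_y$ meets every path from $x$ to $y$ in $G'$.

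Put $S(x,r):=\bigcup_{y\in Y}S_y$. Given a path from $B(x,r)$ to $V\setminus B(x,4r)$, stop it when it first hits $\Sigma(x,4r)$. Extend it by geodesics, backward to $x$ and forward to the nearest $y\in Y$. The result lies in $G'$, so it meets $S_y$. The two extensions avoid $S_y$, and therefore the original path meets $S_y$.
\end{proof}

A consequence is that
\begin{equation}\label{eq:thin}
S(x,r)\text{ is covered by }\lesssim r/s\text{ balls of radius }s,\qquad1\leq s\leq r,
\end{equation}
and that every $s$-separated subset of $S(x,r)$ has $\lesssim r/s$ points.

\subsection{Averaging over scales}\label{sec:weights}

\begin{lemma}\label{lem:step}
There is an integer $\Lambda=\Lambda(d,K)\geq2$ with the following property. If some $s$-admissible weight has cost at most $M$ at scale $s$, then some $\Lambda s$-admissible weight has cost at most $\frac12\Lambda^\zeta M$ at scale $\Lambda s$.
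\end{lemma}

Let us first deduce Theorem~\ref{thm:weights}. The constant weight $1$ is $1$-admissible, with cost at most $K$. By induction, there is a $\Lambda^n$-admissible weight with cost at most $K2^{-n}\Lambda^{n\zeta}$ at scale $\Lambda^n$. For $\Lambda^n\leq s<\Lambda^{n+1}$, this weight is $s$-admissible, and by \eqref{eq:net} its cost at scale $s$ is larger by at most a constant factor. So we may take $\e_0:=\min\{\log_\Lambda2,\zeta/2\}$.

To prove the lemma, let $\omega$ be the given weight and write $\mu(A):=\sum_{v\in A}\omega(v)^2$. By \eqref{eq:net},
\begin{equation}\label{eq:mu}
\mu(B(x,r))\lesssim(r/s)^dM,\qquad r\geq s.
\end{equation}
The proof uses integer parameters $L$ and $k$, chosen at the end. Implicit constants do not depend on them.

\begin{proof}[Proof of Lemma~\ref{lem:step} for $2<d\leq3$]
Let $L\geq2$ and $k\geq1$. Put $r_j:=L^js$, $\Lambda:=6L^k$ and $R:=\Lambda s$. For $1\leq j\leq k$, let $Z_j$ be an $r_j$-net of $V$, and define
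\[
A_j:=\bigcup_{z\in Z_j}B\big(S(z,r_j),r_{j-1}\big),\qquad
\omega':=\frac{54L}{\Lambda k}\,\omega\sum_{j=1}^k\1_{A_j}.
\]

We first check that $\omega'$ is $R$-admissible. Let $\gamma$ have span at least $R$, and fix $j$. By Observation~\ref{obs:subpaths}, $\gamma$ has at least $R/(18r_j)$ disjoint subpaths of span at least $6r_j$. Each starts in $B(z,r_j)$ for some $z\in Z_j$ and ends outside $B(z,4r_j)$, so it contains a vertex $v\in S(z,r_j)$. One of its endpoints is at distance at least $3r_j$ from $v$. It therefore has a subpath of span $r_{j-1}$ inside $B(v,r_{j-1})\subseteq A_j$, and this subpath has $\omega$-weight at least $r_{j-1}/(3s)$. Hence
\[
\sum_{v\in\gamma\cap A_j}\omega(v)\geq\frac{R}{18r_j}\cdot\frac{r_{j-1}}{3s}=\frac{\Lambda}{54L}.
\]
Summing over $j$ gives $\omega'(\gamma)\geq1$.

We now bound the cost. Let $r\geq r_j$. Only points $z\in Z_j\cap B(x,5r)$ contribute to $A_j\cap B(x,r)$. By \eqref{eq:net} and \eqref{eq:thin}, this set is covered by
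\begin{equation}\label{eq:cover}
\lesssim L\,(r/r_j)^d=L^{1-d}(r/r_{j-1})^d\quad\text{balls of radius }2r_{j-1}.
\end{equation}
Together with \eqref{eq:mu}, this gives
\begin{equation}\label{eq:single}
\mu(A_j\cap B(x,r))\lesssim L^{1-d}(r/s)^dM,\qquad r\geq r_j .
\end{equation}
If $i<j$, then $2r_{j-1}\geq r_i$. So \eqref{eq:single}, with $i$ in place of $j$, applies to each of the balls in \eqref{eq:cover}. Taking $r=R$ there, we get
\[
\mu(A_i\cap A_j\cap B(x,R))\lesssim L^{2-2d}\Lambda^dM.
\]
Expanding the square in the definition of $\omega'$ now yields
\[
\sum_{v\in B(x,R)}\omega'(v)^2\lesssim\frac{L^2}{\Lambda^2k^2}\big(kL^{1-d}+k^2L^{2-2d}\big)\Lambda^dM
=\Big(\frac{L^{3-d}}{k}+L^{-2(d-2)}\Big)\Lambda^{\zeta}M .
\]
Since $d>2$, choosing first $L$ and then $k$ large makes the cost at most $\frac12\Lambda^\zeta M$.
\end{proof}

When $d>3$, we instead surround one separator by many disjoint separators of comparable size.

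\begin{proof}[Proof of Lemma~\ref{lem:step} for $d>3$]
Let $k\geq1$. Put $r_j:=10^js$, $r:=r_{k+1}$ and $\Lambda:=10^{k+2}$, so that $\Lambda s=10r$. Fix $x\in V$ and let $S:=S(x,2r)$. For $1\leq j\leq k$, let $Z_j$ be an $r_j$-net of $S$, and define
\[
S_j:=\Big\{v\in\bigcup_{z\in Z_j}S(z,2r_j):d_G(v,S)>r_j\Big\},\qquad A_j:=B(S_j,s).
\]
Every $v\in A_j$ satisfies $r_j-s<d_G(v,S)\leq6r_j+s$. Hence the sets $A_j$ are pairwise disjoint and contained in $B(x,7r)$. We have $|Z_j|\lesssim r/r_j$, so by \eqref{eq:thin} the set $S_j$ is covered by $\lesssim r/s$ balls of radius $s$. Thus $\mu(A_j)\lesssim\Lambda M$.

Let $\gamma$ be a simple path from a vertex $u\in B(x,r)$ to $V\setminus B(x,8r)$. We claim that $\sum_{v\in\gamma\cap A_j}\omega(v)\geq1$ for every $j$. The path meets $S$, and $d_G(u,S)>r\geq10r_j$. Let $v'$ be the first vertex of $\gamma$ with $d_G(v',S)\leq r_j$, and choose $z\in Z_j$ with $v'\in B(z,2r_j)$. The part of $\gamma$ from $u$ to $v'$ joins $V\setminus B(z,8r_j)$ to $B(z,2r_j)$, so it contains a vertex $v\in S(z,2r_j)$. As $S(z,2r_j)$ is disjoint from $B(z,2r_j)$, the vertex $v$ comes strictly before $v'$. Therefore $v\in S_j$. Since $d_G(u,v)\geq4r_j\geq s$, the path $\gamma$ has a subpath of span $s$ inside $B(v,s)\subseteq A_j$. This proves the claim.

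It follows that $\omega_x:=\frac1k\,\omega\sum_j\1_{A_j}$ satisfies $\omega_x(\gamma)\geq1$ for all such $\gamma$. It is supported in $B(x,7r)$, and disjointness gives $\sum_v\omega_x(v)^2\lesssim\Lambda M/k$.

Finally, let $Z$ be an $r$-net of $V$ and put $\omega':=\max_{x\in Z}\omega_x$. A path of span at least $10r$ starts in $B(x,r)$ for some $x\in Z$ and ends outside $B(x,8r)$. So $\omega'$ is $\Lambda s$-admissible. A ball of radius $10r$ meets the supports of $O(1)$ of the weights $\omega_x$ with $x\in Z$, so the cost of $\omega'$ is $\lesssim\Lambda M/k$. For large $k$, this is at most $\frac12\Lambda M$.
\end{proof}

\subsection{Annular resistances}

Given a weight $\omega$, assign the length $\ell(uv):=\omega(u)+\omega(v)$ to each edge, and let $d_\omega$ be the resulting path pseudometric. A path $\gamma$ with at least one edge has length at least $\omega(\gamma)$. By the Dirichlet principle, the next lemma implies Theorem~\ref{thm:resist}.

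\begin{lemma}\label{lem:cutoff}
For every $x\in V$ and integer $R\geq1$, there is a function $\varphi:V\to[0,1]$ that equals $1$ on $B(x,R)$, vanishes outside $B(x,2R)$, and satisfies $\cE(\varphi)\lesssim R^{\zeta-\e_0}$.
\end{lemma}

\begin{proof}
Take $\omega$ from Theorem~\ref{thm:weights} with $s=R$, and put $\varphi(v):=\max\{1-d_\omega(v,B(x,R)),0\}$. By admissibility, $\varphi$ vanishes outside $B(x,2R)$. Since $|\varphi(u)-\varphi(v)|\leq\ell(uv)$ on every edge and degrees are bounded, $\cE(\varphi)\lesssim\sum_{v\in B(x,2R+1)}\omega(v)^2\lesssim R^{\zeta-\e_0}$.
\end{proof}

\subsection{Speed of the random walk}

The following inequality takes the place of stationarity.

\begin{lemma}\label{lem:hardy}
Let $s\geq1$ be an integer. If $\sigma:V\to[0,\infty)$ satisfies $\sum_{v\in B(x,s)}\sigma(v)\leq M$ for all $x$, then for every $h\in\ell^2$,
\[
\sum_v\sigma(v)h(v)^2\lesssim Ms\Big(\frac{\|h\|^2}{s^{d+1}}+\cE(h)\Big).
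\]
\end{lemma}

\begin{proof}
Let $B=B(z,s)$, and let $\cE_B(h)$ be the energy of $h$ on the edges inside $B$. Any $u,v\in B$ are joined within $B$ by a simple path with at most $2s$ edges. By Cauchy--Schwarz, $h(v)^2\leq2h(u)^2+4s\,\cE_B(h)$. Averaging over $u\in B$ and summing against $\sigma(v)$ gives
\[
\sum_{v\in B}\sigma(v)h(v)^2\lesssim M\Big(s^{-d}\sum_{u\in B}h(u)^2+s\,\cE_B(h)\Big).
\]
Now sum over $z$ in an $s$-net of $V$. These balls cover $V$, with bounded overlap by \eqref{eq:net}.
\end{proof}

We combine this with the exponential weight method of Agmon and Davies \cite{Agm82,Dav87}, applied to the metric $d_\omega$.

\begin{proof}[Proof of Theorem~\ref{thm:speed}(a)]
Let $s:=\lceil t^{1/(d+1)}\rceil$ and $M:=s^{\zeta-\e_0}$, and take $\omega$ from Theorem~\ref{thm:weights}. Put $\lambda:=c_0(Ms)^{-1/2}$, where $c_0>0$ is a small constant depending on $d$ and $K$. For a parameter $T>0$, define
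\[
\psi:=\min\{\lambda\,d_\omega(x,\cdot),T\},\qquad\phi:=e^\psi .
\]
Every edge has $\ell(uv)\lesssim M^{1/2}$. So if $c_0$ is small, then $|\psi(u)-\psi(v)|\leq\lambda\ell(uv)\leq1$.

Let $q:=t/(t+1)$ and $f:=(I-qP)^{-1}\delta_x\in\ell^2$. Explicitly,
\[
f(v)=\frac1{\deg(v)}\sum_{n\geq0}q^n\,\Pr_x[X_n=v],
\]
so $f\geq0$ and $f(x)\leq t+1$. The defining equation can be written as $f/t+(I-P)f=\delta_x/q$. Take the inner product with $\phi^2f$, put $h:=\phi f$, and use \eqref{eq:identity} and $\phi(x)=1$:
\begin{equation}\label{eq:agmon}
\frac{\|h\|^2}{t}+\cE(h)=\frac{f(x)}{q}+\sum_{uv\in E}h(u)h(v)\cdot4\sinh^2\Big(\frac{\psi(u)-\psi(v)}2\Big).
\end{equation}
For $|y|\leq1$ we have $4\sinh^2(y/2)\leq2y^2$. Hence the last sum is at most $\lambda^2\sum_v\sigma(v)h(v)^2$, where $\sigma(v):=\sum_{u\sim v}\ell(uv)^2$. The sum of $\sigma$ over any ball of radius $s$ is $\lesssim M$, and $s^{d+1}\geq t$. Lemma~\ref{lem:hardy} therefore gives
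\[
\lambda^2\sum_v\sigma(v)h(v)^2\lesssim c_0^2\Big(\frac{\|h\|^2}{t}+\cE(h)\Big).
\]
For small $c_0$, the last sum in \eqref{eq:agmon} is thus at most half of the left side. As $f(x)/q\leq4t$, we conclude that $\|h\|^2\leq8t^2$. Letting $T\to\infty$ gives $f(v)\leq3t\,e^{-\lambda d_\omega(x,v)}$ for every $v$.

By Observation~\ref{obs:subpaths}, $d_\omega(x,v)\geq d_G(x,v)/(3s)$ whenever $d_G(x,v)\geq s$. Also $q^{-t}\leq e$. So for integers $s\leq r\leq t$,
\[
\Pr_x\Big[\max_{n\leq t}d_G(x,X_n)\geq r\Big]\leq\sum_{v\in\Sigma(x,r)}\sum_{n\leq t}\Pr_x[X_n=v]\lesssim\sum_{v\in\Sigma(x,r)}f(v)\lesssim t^{d+1}e^{-r/D},
\]
where $D:=3s/\lambda$. For $r>t$, the probability is zero. Note that $D\gtrsim s$ and, since $\beta=\frac{3+\zeta}{2(d+1)}$,
\[
D\asymp s^{(3+\zeta-\e_0)/2}\asymp t^{\beta-\e_0/(2d+2)}.
\]
Summing over $r$ shows that the expected maximum is $\lesssim D\log(2t)$. This proves the claim with $\e:=\e_0/(4d+4)$.
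\end{proof}

\subsection{The rate of transience}

A single inequality relates displacement to late returns. It gives both of the remaining parts of Theorems~\ref{thm:rate} and~\ref{thm:speed}.

\begin{lemma}\label{lem:returns}
For every $x\in V$ and all integers $R,t\geq1$,
\[
\Pr_x[X_t\in B(x,R)]^2\lesssim R^{\zeta}\,\ret_{2t}(x).
\]
\end{lemma}

\begin{proof}
Take $\varphi$ from Lemma~\ref{lem:cutoff}. For $q\in(0,1)$, the operator $I-qP$ is positive and invertible. By Cauchy--Schwarz,
\[
\big(\E_x\varphi(X_t)\big)^2=\langle\varphi,P^t\delta_x\rangle^2\leq\langle\varphi,(I-qP)\varphi\rangle\,\langle P^t\delta_x,(I-qP)^{-1}P^t\delta_x\rangle .
\]
As $q\uparrow1$, the two factors on the right tend to $\cE(\varphi)$ and $\ret_{2t}(x)/\deg(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}(a)]
Let $\e,C$ be as in Theorem~\ref{thm:speed}(a), and put $R:=\lceil2Ct^{\beta-\e}\rceil$. By Markov's inequality, $\Pr_x[X_t\in B(x,R)]\geq1/2$. Lemma~\ref{lem:returns} gives $\ret_t(x)\geq\ret_{2t}(x)\gtrsim R^{-\zeta}\gtrsim t^{-\theta+\zeta\e}$.
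\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}(b)]
Take $G$ and $o$ from Theorem~\ref{thm:examples}, with $\eta$ so small that $2\beta\eta/\zeta\leq\e$. By Lemma~\ref{lem:returns},
\[
\Pr_o[X_t\in B(o,R)]^2\leq C_1R^\zeta\,t^{-\beta(\zeta-2\eta)}
\]
for a constant $C_1$ depending on $G$. For a small $c>0$ and all large $t$, the right side is at most $1/4$ when $R=\lfloor c\,t^{\beta-2\beta\eta/\zeta}\rfloor$. Then $\E_o\,d_G(o,X_t)\geq R/2$. The finitely many remaining $t\geq1$ only affect the constant, since the expectation is positive for each of them.
\end{proof}

\subsection{Unimodular random graphs}

For a typical starting point, the resistance bound can be used directly at the scale of the displacement.

\begin{lemma}\label{lem:typical}
For integers $R,t\geq1$, let $p(y):=\Pr_y[\max_{n\leq t}d_G(y,X_n)>3R]$. Then for every $x\in V$,
\[
\sum_{y\in B(x,R)}p(y)^2\lesssim t\,R^{\zeta-\e_0}.
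\]
\end{lemma}

\begin{proof}
Let $\tau$ be the first time at which the walk is outside $B(x,2R)$. Put $q:=t/(t+1)$ and $f(y):=\E_y[q^\tau]\in[0,1]$. On $B(x,2R)$ we have $f=qPf$, that is, $(I-P)f=-f/t$. Take the inner product with $\varphi^2f$, where $\varphi$ is the function from Lemma~\ref{lem:cutoff}. By \eqref{eq:identity},
\[
\frac{\|\varphi f\|^2}{t}+\cE(\varphi f)=\sum_{uv\in E}f(u)f(v)\big(\varphi(u)-\varphi(v)\big)^2\leq\cE(\varphi)\lesssim R^{\zeta-\e_0}.
\]
For $y\in B(x,R)$, we have $\varphi(y)=1$ and $p(y)\leq\Pr_y[\tau\leq t]\leq e\,f(y)$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unimodular}]
Let each vertex $y$ send mass $p(y)^2$ to every vertex of $B(y,R)$. By unimodularity and Lemma~\ref{lem:typical},
\[
K^{-1}R^d\,\E[p(\rho)^2]\leq\E\Big[\sum_{y\in B(\rho,R)}p(y)^2\Big]\lesssim t\,R^{\zeta-\e_0}.
\]
Hence $\E[p(\rho)]\lesssim(t/R^\nu)^{1/2}$, where $\nu:=d-\zeta+\e_0=\max\{2,d-1\}+\e_0$. Since $\nu>2$, summing over $R$ gives
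\[
\E\Big[\max_{n\leq t}d_G(\rho,X_n)\Big]\lesssim1+\sum_{R\geq1}\min\big\{1,(t/R^\nu)^{1/2}\big\}\lesssim t^{1/\nu}.\qedhere
\]
\end{proof}

\end{document}
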